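\documentclass{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linktocpage,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Rot}{Rot}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}

\title{Exotic spheres and real Cremona transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
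We show that the fourth power of every diffeomorphism of $\Sp^n$, $n\geq5$, is a Lipschitz limit of real Cremona transformations with at most one real base-point. We realise all Kervaire spheres, and all exotic spheres of dimension $7$, $8$ and $16$, by birational diffeomorphisms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sp^n\subset\R^{n+1}$ be the unit sphere, $\Diff(\Sp^n)$ its group of $C^\infty$-diffeomorphisms and $\Aut(\Sp^n)\subset\Diff(\Sp^n)$ the subgroup of birational diffeomorphisms. The stereographic projection makes $\Aut(\Sp^n)$ a subgroup of the real Cremona group $\Bir_\R(\PP^n)$.

For $n=2$, these groups are well understood. By Zimmermann's theorem \cite{Zim18}, the abelianisation of $\Bir_\R(\PP^2)$ is an uncountable sum of copies of $\Z/2\Z$, the group $\Aut(\Sp^2)$ surjects onto it, and the commutator subgroup of $\Bir_\R(\PP^2)$ is perfect. Koll\'ar and Mangolte \cite{KM09} proved that on every real rational surface the birational diffeomorphisms are dense among all diffeomorphisms.

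In higher dimension, quotients of Cremona groups have been obtained from the base-loci of birational maps \cite{BLZ21,LS24}. The density problem meets a difficulty of a different nature. For $n\geq5$, gluing two discs along an orientation preserving diffeomorphism $f$ of $\Sp^n$ yields a homotopy sphere $\Sigma(f)$, and this induces an isomorphism
\[\Sigma\colon\pi_0\Diff^+(\Sp^n)\stackrel{\simeq}{\longrightarrow}\Theta_{n+1}\]
onto the Kervaire--Milnor group of homotopy $(n+1)$-spheres. The introduction of \cite{KM09} asserts that $\Aut(\Sp^n)$ is dense in $\Diff(\Sp^n)$ for all $n\geq2$, as a consequence of a theorem of Lukatskii \cite{Luk77}. That theorem concerns the identity component. It leaves open whether the components corresponding to exotic spheres can be reached by Cremona transformations, and our main result is about these components.

We write $\Sp^n=\R^n\cup\{\infty\}$. A \emph{birational homeomorphism} is a birational map that extends to a homeomorphism of $\Sp^n$. We say that $f$ is the \emph{Lipschitz limit} of maps $f_i\colon\Sp^n\to\Sp^n$ if the supremum norm and the Lipschitz constant of $f_i-f\colon\Sp^n\to\R^{n+1}$ tend to $0$. On $\Diff(\Sp^n)$ this is $C^1$-convergence, so it separates the components.

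\begin{Thm}\label{main}
Let $n\geq5$ and $f\in\Diff^+(\Sp^n)$. Put $d=2$ if $n$ is even and $d=4$ if $n$ is odd.
\begin{enumerate}
\item\label{main:1} Suppose that $\Sigma(f)\in d\,\Theta_{n+1}$, which holds for instance if $\Sigma(f)$ has odd order. Then $f$ is the Lipschitz limit of birational homeomorphisms whose only possible real base-point is $\infty$. The convergence is $C^\infty$ on compact subsets of $\R^n$.
\item\label{main:2} In each of the following cases, $f$ is a $C^\infty$-limit of elements of $\Aut(\Sp^n)$:
\begin{itemize}
\item $n$ is divisible by $4$ and $\Sigma(f)$ is the Kervaire sphere;
\item $n\in\{6,7,15\}$;
\item $n=9$ and $\Sigma(f)$ has order $3$;
\item $n=14$ and $\Sigma(f)$ bounds a parallelisable manifold.
\end{itemize}
\end{enumerate}
\end{Thm}

The first statement applies to the whole odd part of $\Theta_{n+1}$ in every dimension, and its proof needs no list of exotic spheres. For $n=4k-2$ it reaches at least $2^{2k-3}(2^{2k-1}-1)$ components of $\Diff^+(\Sp^n)$, by \cite{KerM63}.

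\begin{Cor}\label{cor dense}
The group $\Aut(\Sp^n)$ is dense in $\Diff(\Sp^n)$ for $n=6,7,15$. If $n\geq5$ and $\Theta_{n+1}$ has odd order, for instance if $n=12$, then every diffeomorphism of $\Sp^n$ is a Lipschitz limit of birational homeomorphisms.
\end{Cor}

Smooth topology also provides quotients that are not $2$-groups. We write $\Aut^+(\Sp^n)=\Aut(\Sp^n)\cap\Diff^+(\Sp^n)$.

\begin{Cor}\label{cor quotient}
The groups $\Aut^+(\Sp^6)$, $\Aut^+(\Sp^9)$ and $\Aut^+(\Sp^{14})$ surject onto $\Z/28\Z$, $\Z/3\Z$ and $\Z/8128\Z$ respectively. None of them is generated by involutions.
\end{Cor}

The closest earlier work consists of explicit formulas in low dimensions. Exotic diffeomorphisms of $\Sp^6$ and $\Sp^{14}$ were written down by Dur\'an, Mendoza and Rigas \cite{Dur01,DMR04} and deformed to rational expressions in \cite{DR09}; we claim no priority for these two dimensions. Speran\c{c}a \cite{Spe16} gave transcendental formulas on $\Sp^7$ and $\Sp^9$ and treated Kervaire spheres by the same method. Theorem~\ref{main} does not prove the full assertion of \cite{KM09}; Remark~\ref{rmk open} says what is left.

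The article is organised as follows. Section~\ref{section basic} fixes the notation and recalls what we need about diffeomorphism groups. In Section~\ref{section families} we approximate null-homotopic families of diffeomorphisms by regular families, keeping an antipodal symmetry. In Section~\ref{section one} we show that twice an exotic class comes from such a family, and we control the resulting Cremona transformations at infinity. Section~\ref{section none} gives a regular formula for Milnor's plumbing construction. Section~\ref{section proof} deduces the theorem and its corollaries.

\section{Basic notions}\label{section basic}

\subsection{Regular maps}
A function on a real algebraic set is \emph{regular} if it is a quotient of two polynomials whose denominator has no zero on the set. This condition is local \cite[\S3.2]{BCR98}. A \emph{birational diffeomorphism} is a regular bijection with regular inverse.

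We identify $\Sp^m$ with $\R^m\cup\{\infty\}$ by
\[y\mapsto\frac{(2y,\,1-|y|^2)}{1+|y|^2}.\]
The orthogonal maps of $\R^m$, the translations $T_a\colon y\mapsto y+a$ and the inversion $\iota\colon y\mapsto y/|y|^2$ extend to birational diffeomorphisms of $\Sp^m$. The map $(a,y)\mapsto T_a(y)$ is regular on $\R^m\times\Sp^m$.

\subsection{Twisted spheres}
For $n\geq5$, the map $\Sigma$ is an isomorphism by the theorems of Smale and Cerf \cite{Cer70}. Extension by the identity identifies $\pi_0\Diff^+(\Sp^n)$ with the group of components of $\Diff_c(\R^n)$, the group of compactly supported diffeomorphisms. Reversing the orientation of a homotopy sphere gives its inverse \cite{KerM63}. Hence
\begin{equation}\label{eq sign}
\Sigma(LfL^{-1})=\det(L)\,\Sigma(f)\qquad\text{for } f\in\Diff_c(\R^n),\ L\in\mathrm{O}(n).
\end{equation}

\begin{Def}
Let $n=j+m$. A class in $\Theta_{n+1}$ is \emph{fibred over $\R^j$} if it is represented by an element of $\Diff_c(\R^j\times\R^m)$ of the form $(z,x)\mapsto(z,\varphi_z(x))$.
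\end{Def}

These classes form the image of the Gromoll map $\pi_j\Diff_\partial(D^m)\to\Theta_{n+1}$, where $\Diff_\partial(D^m)$ is the group of diffeomorphisms of the disc that are the identity near the boundary \cite{Gro66,CSS18}. The following lemma is well known.

\begin{Lem}\label{lem gromoll}
If $n\geq6$, every element of $\Theta_{n+1}$ is fibred over $\R$. If $n\geq13$, every element of $2\,\Theta_{n+1}$ is fibred over $\R^2$.
\end{Lem}

\begin{proof}
Let $C(D^m)$ be the group of pseudo-isotopies of $D^m$. Restricting a pseudo-isotopy to its free end gives exact sequences
\[\pi_{i+1}\Diff_\partial(D^m)\longrightarrow\pi_i\Diff_\partial(D^{m+1})\longrightarrow\pi_iC(D^m),\]
and the Gromoll maps are composites of the left arrows. Cerf's theorem states that $\pi_0C(D^m)=0$ for $m\geq5$ \cite{Cer70}, which gives the first claim. For $m\geq11$ we have
\[\pi_1C(D^m)\simeq\pi_3\mathrm{Wh}^{\Diff}(*)\simeq\Z/2\Z,\]
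by Igusa's stability theorem \cite{Igu88}, the stable parametrised $h$-cobordism theorem \cite{WJR13} and \cite{BW87}. So twice any element of $\pi_1\Diff_\partial(D^{n-1})$ comes from $\pi_2\Diff_\partial(D^{n-2})$ if $n\geq13$.
\end{proof}

\section{Families of birational diffeomorphisms}\label{section families}

In this section, $m\geq2$. We use the twisting maps of \cite{HM09,KM09} and the method of Anders\'en and Lempert \cite{AL92}, which approximates a flow by decomposing its vector field.

\subsection{Twisting fields}
Let the circle act on $\Sp^m$ by rotating the first two coordinates of $\R^m$, and let $\xi$ be the vector field of this action. Its orbits are the fibres of the projection $\pi\colon\Sp^m\to\R^{m-1}$ onto the last $m-1$ coordinates of $\R^{m+1}$. For a smooth function $\theta$ that is constant on the orbits, we denote by $\Rot(\theta)$ the diffeomorphism that rotates each point $w$ by the angle $\theta(w)$. The flow of $\theta\xi$ is $\Rot(t\theta)$.

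\begin{Def}\label{def twisting}
A \emph{twisting field} is a vector field $\gamma_*(\theta\xi)$ on $\Sp^m$ that vanishes near $\infty$, where $\theta$ is smooth and constant on the orbits, and
\[\gamma=T_ak\quad\text{or}\quad\gamma=T_c\,\iota\,T_ak,\qquad a,c\in\R^m,\ k\in\mathrm{O}(m).\]
We call it \emph{Euclidean} in the first case.
\end{Def}

\begin{Lem}\label{lem span}
Every smooth vector field with compact support in $\R^m$ is a $C^\infty$-limit on $\Sp^m$ of finite sums of twisting fields.
\end{Lem}

\begin{proof}
By the Hahn--Banach theorem, it suffices to show that a continuous linear form that kills all twisting fields vanishes on $\R^m$. On $\R^m$ such a form reads $V\mapsto\int\tau(V)\,dy$, where $\tau$ is a $1$-form with distribution coefficients. The set of twisting fields is invariant under translations, so the mollifications of $\tau$ also kill it. We can therefore assume that $\tau$ is smooth.

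Every round circle $C\subset\R^m$ is the image of an orbit by some $T_ak$. Letting $\theta$ concentrate on this orbit, we get $\int_C\tau=0$. This holds for all round circles, so $d\tau=0$.

Now let $I=T_c\,\iota$. If $W$ is a Euclidean twisting field that vanishes near $0$, then $I_*W$ is a twisting field, and so
\[0=\int\tau(I_*W)\,dy=\int|w|^{-2m}\,(I^*\tau)(W)\,dw.\]
By the previous argument, $|w|^{-2m}I^*\tau$ is closed on $\R^m\setminus\{0\}$. As $I^*\tau$ is closed too, we find $d|w|\wedge I^*\tau=0$. This means that $\tau(y)$ is proportional to $y-c$ for all $y\neq c$. Since $c$ is arbitrary and $m\geq2$, it follows that $\tau=0$.
\end{proof}

\subsection{Symmetric families}
We fix $j\geq0$ and $\varepsilon\in\{1,-1\}$, and we also write $\varepsilon$ for the map $y\mapsto\varepsilon y$ of $\Sp^m$.

\begin{Def}
A \emph{family} is a diffeomorphism $g$ of $\Sp^j\times\Sp^m$ of the form $(\omega,y)\mapsto(\omega,g_\omega(y))$. It is \emph{symmetric} if $g_{-\omega}=\varepsilon g_\omega\varepsilon$ for all $\omega$. We denote by $\cA$ the group of symmetric families $h$ that are birational diffeomorphisms of $\Sp^j\times\Sp^m$ and such that each $h_\omega$ fixes $\infty$ with differential $\Id$.
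\end{Def}

\begin{Prop}\label{prop families}
Let $(g^t)_{t\in[0,1]}$ be a smooth path of symmetric families with $g^0=\Id$, all equal to the identity on a fixed neighbourhood of $\Sp^j\times\{\infty\}$. Then $g^1$ lies in the $C^\infty$-closure $\overline{\cA}$ of $\cA$.
\end{Prop}

\begin{proof}
Let $\mathfrak a$ be the set of vector fields on $\Sp^j\times\Sp^m$ whose flow lies in the group $\overline{\cA}$. It is closed, because flows depend continuously on vector fields, and it is a vector space by the Trotter product formula. The map $g^1$ is a limit of compositions of flows of the fields $\dot g^t\circ(g^t)^{-1}$. These fields are tangent to the fibres $\Sp^m$, invariant under $(\omega,y)\mapsto(-\omega,\varepsilon y)$, and zero near $\Sp^j\times\{\infty\}$. It suffices to show that every field $V$ with these three properties lies in $\mathfrak a$.

Using a partition of unity made of even functions on $\Sp^j$, we can assume that $V$ is supported over $U\cup-U$, where $U\subset\Sp^j$ is a small open cap. Over $U$, the field $V$ is a limit of finite sums of fields $\chi(\omega)W(y)$, with $\chi$ compactly supported in $U$ and $W$ compactly supported in $\R^m$. By Lemma~\ref{lem span}, we are reduced to
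\[V=\chi(\omega)\,W+\chi(-\omega)\,\varepsilon_*W,\]
where $W=\gamma_*(\theta\xi)$ is a twisting field.

Choose a smooth function $\kappa$ on $\Sp^j$ with $\kappa=1$ on $U$ and $\kappa(-\omega)=\varepsilon\kappa(\omega)$. Let $\gamma_\omega$ be obtained from $\gamma$ by replacing the vectors $a,c$ of Definition~\ref{def twisting} by $\kappa(\omega)a,\kappa(\omega)c$. As $\varepsilon$ commutes with $\iota$ and $k$, we have $\gamma_{-\omega}=\varepsilon\gamma_\omega\varepsilon$. As it also commutes with the circle action, the flow of $V$ is the family
\[\gamma_\omega\circ\Rot(t\vartheta_\omega)\circ\gamma_\omega^{-1},\qquad\text{where }\ \vartheta_\omega(w)=\chi(\omega)\theta(w)+\chi(-\omega)\theta(\varepsilon w).\]
It is enough to treat small $t$. Put
\[e_\omega(w)=|\pi(w)-\pi(\gamma_\omega^{-1}(\infty))|^2.\]
The zero set of $e_\omega$ is the orbit of $\gamma_\omega^{-1}(\infty)$, so $\vartheta$ vanishes near the zero set of $e$. Hence $\tan(t\vartheta/2)=e\mu$ for a smooth function $\mu$ on $\Sp^j\times\Sp^m$. Both $e$ and $\mu$ are invariant under the compact group of linear maps generated by the circle and by $(\omega,w)\mapsto(-\omega,\varepsilon w)$.

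By the Weierstrass theorem and averaging, we can approximate $\kappa$ and $\mu$ in the $C^\infty$-topology by polynomials $\kappa'$ and $\mu'$ with the same symmetries. Define $\gamma'$ and $e'$ from $\kappa'$ as above. The symmetric family
\[h_\omega=\gamma'_\omega\circ\Rot\bigl(2\arctan(e'_\omega\mu'_\omega)\bigr)\circ(\gamma'_\omega)^{-1}\]
approximates the flow of $V$ at time $t$. The sine and cosine of $2\arctan r$ are regular functions of $r\in\R$, so $h$ is regular. So is its inverse, which is obtained by changing the sign of $\mu'$. Finally, $e'_\omega$ vanishes to order at least two at $(\gamma'_\omega)^{-1}(\infty)$, so $h_\omega$ fixes $\infty$ with differential $\Id$. Thus $h\in\cA$.
\end{proof}

Without parameters, we recover the known statement about the identity component.

\begin{Cor}[\cite{Luk77,KM09}]\label{cor identity}
For $m\geq2$, the closure of $\Aut(\Sp^m)$ contains the identity component of $\Diff(\Sp^m)$.
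\end{Cor}

\begin{proof}
By fragmentation, this component is generated by end-points of isotopies that have compact support in the complement of a point. After a rotation, this point is $\infty$. Apply Proposition~\ref{prop families} with $j=0$ and $\varepsilon=1$.
\end{proof}

\section{Transformations with one real base-point}\label{section one}

In this section $n=j+m\geq6$, and we choose
\[(j,\varepsilon)=(1,-1)\ \text{ if $n$ is even},\qquad(j,\varepsilon)=(2,1)\ \text{ if $n$ is odd}.\]

\noindent{\bf Idea:} A symmetric family is a family over the real projective space $\PP^j(\R)$. Restricting it to the affine chart $\R^j$ gives a diffeomorphism of $\R^n$. This diffeomorphism can be exotic even if the family is null-homotopic, because the homotopy is allowed to cross the hyperplane at infinity of $\PP^j(\R)$.

\subsection{From families to Cremona transformations}
For $z\in\R^j$, we put
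\[\rho=\sqrt{1+|z|^2},\qquad\omega(z)=\frac{(1,z)}{\rho}\in\Sp^j,\qquad\lambda=\begin{cases}\rho,&\varepsilon=-1,\\1,&\varepsilon=1.\end{cases}\]
To a family $g$ such that every $g_\omega$ fixes $\infty$, we associate the diffeomorphism
\[G_g\colon\R^j\times\R^m\to\R^j\times\R^m,\qquad(z,x)\mapsto\bigl(z,\ \lambda\,g_{\omega(z)}(x/\lambda)\bigr).\]
The map $g\mapsto G_g$ is a group homomorphism. Like any diffeomorphism of $\R^n$, the map $G_g$ extends to a homeomorphism of $\Sp^n$ fixing $\infty$.

\begin{Lem}\label{lem rational}
If $h\in\cA$, then $G_h$ is a birational diffeomorphism of $\R^n$.
\end{Lem}

\begin{proof}
The expression $\lambda h_{(1,z)/\rho}(x/\lambda)$ defines a regular map from the real algebraic set $\{(z,x,\rho)\mid\rho^2=1+|z|^2\}$ to $\R^m$. Changing the sign of $\rho$ replaces $(\omega,\lambda)$ by $(-\omega,\varepsilon\lambda)$. This does not change the expression, because $h$ is symmetric.

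Write a coordinate of this map as $P(\rho)/Q(\rho)$, with $P,Q\in\R[z,x][\rho]$ and $Q$ nowhere zero on the set. It equals
\[\frac{P(\rho)Q(-\rho)+P(-\rho)Q(\rho)}{2\,Q(\rho)Q(-\rho)}.\]
The numerator and denominator are even in $\rho$, so they are polynomials in $(z,x)$, and the denominator has no real zero. Thus $G_h$ is regular, and so is its inverse $G_{h^{-1}}$.
\end{proof}

\begin{Lem}\label{lem estimate}
Let $g$ be a family that is the identity near $\Sp^j\times\{\infty\}$ and such that $G_g$ has compact support. If $h_i\in\cA$ converges to $g$ in the $C^\infty$-topology, then $G_g$ is the Lipschitz limit of the $G_{h_i}$ on $\Sp^n$. The convergence is $C^\infty$ on compact subsets of $\R^n$.
\end{Lem}

\begin{proof}
The last claim is clear. Let $h\in\cA$ be at small $C^3$-distance $\delta$ from $g$. In what follows, the constants implied by $O(\cdot)$ depend only on $g$.

{\bf(1)} \emph{The fibres.} Put $\zeta(\omega,y)=h_\omega(y)-g_\omega(y)$ for $y\in\R^m$. We claim that
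\begin{equation}\label{eq weighted}
|\zeta|+|\partial_\omega\zeta|+(1+|y|)\,|\partial_y\zeta|=O(\delta)\qquad\text{on }\Sp^j\times\R^m.
\end{equation}
This is clear for bounded $y$. For large $y$ we have $g_\omega(y)=y$. In the chart $u=\iota(y)$, we write $\iota h_\omega\iota(u)=u+\nu(\omega,u)$. For every $\omega$, the map $\nu(\omega,\cdot)$ vanishes to order two at $0$, so Taylor's formula gives
\[|\nu|+|\partial_\omega\nu|=O(\delta|u|^2),\qquad|\partial_u\nu|=O(\delta|u|).\]
We have $\zeta=\iota(u+\nu)-\iota(u)$, and $\iota$ is homogeneous of degree $-1$. It follows that $|\zeta|+|\partial_\omega\zeta|=O(\delta)$ and $|\partial_u\zeta|=O(\delta/|u|)$. Since $|\partial u/\partial y|=|u|^2=|y|^{-2}$, this proves \eqref{eq weighted}.

{\bf(2)} \emph{The affine space.} The difference $\eta=G_h-G_g$ has second component $\lambda\,\zeta(\omega(z),y)$, where $y=x/\lambda$, and first component $0$. The derivatives of the second component in $x$ and in $z$ are
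\[\partial_y\zeta\qquad\text{and}\qquad(\zeta-\partial_y\zeta\cdot y)\,d\lambda+\lambda\,\partial_\omega\zeta\circ d\omega.\]
We have $|d\lambda|\leq1$, $\lambda\leq\rho$ and $|d\omega|\leq1/\rho$. So \eqref{eq weighted} gives $|D\eta|=O(\delta)$ on all of $\R^n$. As $|\eta(0)|=O(\delta)$, we also get $|\eta(X)|=O(\delta|X|)$ for $|X|\geq1$.

{\bf(3)} \emph{The point at infinity.} For large $X\in\R^n$ we have $G_h(X)=X+\eta(X)$. Let $\iota$ now denote the inversion of $\R^n$. The differential of $\iota G_h\iota$ at $\iota(X)$ is
\[D\iota(X+\eta(X))\circ(\Id+D\eta(X))\circ D\iota(X)^{-1}.\]
The map $D\iota(X)$ is a similarity and is homogeneous of degree $-2$ in $X$. By (2), the differential above is therefore $\Id+O(\delta)$. So, on a fixed ball around the origin, $\iota G_h\iota-\Id$ is continuous, vanishes at $0$ and has differential $O(\delta)$ away from $0$. Its supremum norm and its Lipschitz constant on this ball are thus $O(\delta)$. The same holds for $G_h-G_g$ on any fixed ball of $\R^n$, and the lemma follows.
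\end{proof}

\subsection{Twice an exotic class}

\begin{Prop}\label{prop double}
Let $\sigma\in\Theta_{n+1}$ be fibred over $\R^j$, and let $f\in\Diff^+(\Sp^n)$ satisfy $\Sigma(f)=2\sigma$. Then $f$ satisfies the conclusion of Theorem~$\ref{main}\,(\ref{main:1})$.
\end{Prop}

\begin{proof}
Let $(z,x)\mapsto(z,\varphi_z(x))$ be a compactly supported representative of $\sigma$. We define a symmetric family $\psi$ by
\[\psi_{\omega(z)}=\varphi_z,\qquad\psi_{-\omega(z)}=\varepsilon\varphi_z\varepsilon,\]
and by $\psi_\omega=\Id$ on the equator $\{\omega_0=0\}$. It is smooth, being the identity over a neighbourhood of the equator. The map $G_\psi$ is conjugate to the chosen representative by $(z,x)\mapsto(z,\lambda x)$, which is isotopic to the identity. Hence $\Sigma(G_\psi)=\sigma$.

Let $R_t\in\SO(j+1)$ be the rotation by the angle $t\pi$ in the $(\omega_0,\omega_1)$-plane. It commutes with $\omega\mapsto-\omega$, so $\psi^t_\omega=\psi_{R_t\omega}$ is a path of symmetric families. Its end-point is
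\[\psi^1_\omega=\varepsilon\,\psi_{-R_1\omega}\,\varepsilon.\]
If $n$ is even, then $-R_1=\Id$ and $\varepsilon=-1$. If $n$ is odd, then $-R_1=\mathrm{diag}(1,1,-1)$ and $\varepsilon=1$. It follows that $G_{\psi^1}=LG_\psi L^{-1}$, where
\[L(z,x)=(z,-x)\ \text{ if $n$ is even},\qquad L(z_1,z_2,x)=(z_1,-z_2,x)\ \text{ if $n$ is odd}.\]
In the first case $m=n-1$ is odd. So $\det(L)=-1$ in both cases, and \eqref{eq sign} gives $\Sigma(G_{\psi^1})=-\sigma$.

The path $g^t=\psi\circ(\psi^t)^{-1}$ satisfies the assumptions of Proposition~\ref{prop families}. The map $G=G_{g^1}$ has compact support, and $\Sigma(G)=2\sigma$. By Proposition~\ref{prop families} and Lemmas~\ref{lem rational} and~\ref{lem estimate}, it is the Lipschitz limit of birational diffeomorphisms $G_i$ of $\R^n$, with $C^\infty$-convergence on compact sets.

Finally, $fG^{-1}$ is isotopic to the identity. By Corollary~\ref{cor identity}, it is the $C^\infty$-limit of a sequence $k_i\in\Aut(\Sp^n)$. By the chain rule, the maps $k_iG_i$ converge to $f$ in the required sense.
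\end{proof}

\section{Transformations without real base-points}\label{section none}

\subsection{The plumbing pairing}
Let $n=p+q\geq5$. Let $\alpha\colon\R^q\to\SO(p)$ and $\beta\colon\R^p\to\SO(q)$ be smooth maps with compact support. The diffeomorphisms
\[A(x,y)=(\alpha(y)x,y),\qquad B(x,y)=(x,\beta(x)y)\]
of $\R^p\times\R^q$ commute outside a compact set. The class of $B^{-1}ABA^{-1}$ defines Milnor's bilinear pairing \cite{Mil59}
\[\sigma_{p,q}\colon\pi_p\SO(q)\times\pi_q\SO(p)\longrightarrow\Theta_{n+1}.\]
Up to sign, its value is the boundary of the plumbing of the two corresponding disc bundles. Signs play no role below. We use the following known values.

\begin{Thm}[\cite{Mil59,EK62,Fra68}]\label{thm values}\
\begin{enumerate}
\item The values of $\sigma_{3,3}$, $\sigma_{3,4}$ and $\sigma_{7,8}$ generate $\Theta_7\simeq\Z/28\Z$, $\Theta_8\simeq\Z/2\Z$ and $\Theta_{16}\simeq\Z/2\Z$ respectively.
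\item The values of $\sigma_{7,7}$ generate the group $bP_{16}\simeq\Z/8128\Z$ of homotopy $15$-spheres that bound parallelisable manifolds.
\item The group generated by the values of $\sigma_{3,6}$ contains the elements of order $3$ of $\Theta_{10}\simeq\Z/6\Z$.
\item If $\tau\in\pi_{2k}\SO(2k)$ maps to the class of the tangent bundle of $\Sp^{2k+1}$ in $\pi_{2k}\SO(2k+1)$, then $\sigma_{2k,2k}(\tau,\tau)$ is the Kervaire sphere $($see also \cite[Corollary 2.2]{CKS18}$)$.
\end{enumerate}
\end{Thm}

\subsection{A regular formula}
Taking $\alpha$ and $\beta$ rational in the commutator gives, in general, a map with a real base-point at infinity. We avoid this by using a special form of $\beta$. We write the points of $\R^{p+1}$ as $u=(u_0,u')$ and let $\SO(p)$ act on $u'\in\R^p$.

\begin{Def}\label{def admissible}
Let $P(u)$ be a $q\times q$ matrix of polynomials on $\R^{p+1}$. It is \emph{admissible} if $P(0)=0$, $\det P(u)>0$ for $u\neq0$, and
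\[P(u)^TP(u)=s(u)\Id\]
for an $\SO(p)$-invariant polynomial $s$. We denote by $[P]\in\pi_p\SO(q)$ the class of $\beta=P/\sqrt s\colon\R^{p+1}\setminus\{0\}\to\SO(q)$.
\end{Def}

\begin{Prop}\label{prop plumbing}
If $P$ is admissible, then $\sigma_{p,q}([P],c)\in\Sigma(\Aut^+(\Sp^n))$ for every $c\in\pi_q\SO(p)$.
\end{Prop}

\begin{proof}
We write the points of $\Sp^n$ as $(u,v)\in\R^{p+1}\times\R^q$ and put $U=\{u\neq0\}\subset\Sp^n$. The formula $\phi(u,v)=s(u)P(u)v/|v|^2$ defines a regular map $\phi\colon\Sp^n\to\Sp^q=\R^q\cup\{\infty\}$. Indeed, in the coordinates of $\R^{q+1}$ it reads
\[\phi=\frac{(2sPv,\ |v|^2-s^3)}{|v|^2+s^3},\]
and the denominator has no zero on $\Sp^n$. For a smooth map $\alpha\colon\Sp^q\to\SO(p)$ with $\alpha(0)=\Id$, we define on $U$
\begin{equation}\label{eq F}
F_\alpha(u,v)=\Bigl(\tilde u,\ \frac{P(\tilde u)^TP(u)}{s(u)}\,v\Bigr),\qquad\text{where }\ \tilde u=\bigl(u_0,\ \alpha(\phi(u,v))\,u'\bigr).
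\end{equation}
As $s(\tilde u)=s(u)$, we have $F_\alpha=b^{-1}ab$, where $a$ and $b$ are the diffeomorphisms of $U$ given by
\[b(u,v)=(u,\beta(u)v),\qquad a(u,w)=\Bigl(u_0,\ \alpha\bigl(s(u)^{3/2}\,w/|w|^2\bigr)u',\ w\Bigr).\]
The argument of $\alpha$ is invariant under $a$. Hence $F_\alpha$ is a diffeomorphism of $U$ with inverse $F_{\alpha^{-1}}$, where $\alpha^{-1}$ is the pointwise inverse.

{\bf(1)} \emph{$F_\alpha$ extends to $\Sp^n$.} Consider the ring of smooth germs at a point with $u=0$, where $|v|=1$. The coordinates of $\phi\in\R^q$ lie in the ideal $(s)$. Since $\alpha(0)=\Id$, so do the entries of $\alpha(\phi)-\Id$, and hence those of $\tilde u-u$ and of $P(\tilde u)-P(u)$. Therefore
\[\frac{P(\tilde u)^TP(u)}{s}=\Id+\Bigl(\frac{P(\tilde u)-P(u)}{s}\Bigr)^TP(u)\]
is smooth. So $F_\alpha$ and $F_{\alpha^{-1}}$ extend to mutually inverse diffeomorphisms of $\Sp^n$. The same argument with a parameter shows that a smooth based homotopy of $\alpha$ gives an isotopy of $F_\alpha$. If $\alpha$ is regular, the argument applies in the local ring of regular functions, and then $F_\alpha\in\Aut(\Sp^n)$.

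{\bf(2)} \emph{The class of $F_\alpha$.} By (1), we can assume that $\alpha=\Id$ near $0$. Then $a$ has compact support in $U$. In the formula for $a$, we deform $s(u)^{3/2}$ linearly to $|u|$. In the formula for $b$, we deform $\beta$ to a map $\beta_0(u/|u|)$, where $\beta_0\colon\Sp^p\to\SO(q)$ equals $\Id$ near the pole $(1,0)$. Throughout, $b^{-1}ab$ is the identity on a fixed neighbourhood of $\{u=0\}$, so we get an isotopy of $\Sp^n$.

We identify $U$ with $\Sp^p\times\R^q$ by $(u,v)\mapsto(u/|u|,v/|u|)$, and the complement of the pole in $\Sp^p$ with $\R^p$ by stereographic projection. Both identifications commute with $\SO(p)\times\SO(q)$. On $\R^p\times\R^q$, the maps $a$ and $b$ are now Milnor's maps $A$ and $B$ for $\alpha\circ\iota$ and $\beta_0$. So $b^{-1}aba^{-1}$ has class $\pm\sigma_{p,q}([P],[\alpha])$.

On $\Sp^n$, the map $a$ has the form $(u_0,u',w)\mapsto(u_0,M(w)u',w)$, where $M$ is a smooth map from the closed unit disc of $\R^q$ to $\SO(p)$. Contracting the disc gives an isotopy from $a$ to a rotation. It follows that
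\[\Sigma(F_\alpha)=\pm\sigma_{p,q}([P],[\alpha]).\]

{\bf(3)} By a theorem of Banecki \cite{Ban24}, every continuous map from a sphere to an orthogonal group is homotopic to a regular map. After multiplying by a constant, $c$ is thus represented by a regular map $\alpha$ with $\alpha(0)=\Id$. We conclude by (1) and (2).
\end{proof}

\begin{Lem}\label{lem admissible}
The classes of admissible matrices generate $\pi_3\SO(3)$, $\pi_3\SO(4)$, $\pi_7\SO(7)$ and $\pi_7\SO(8)$, and a subgroup of index at most $2$ of $\pi_3\SO(6)$. For every $k$, some admissible matrix represents, up to sign, a class $\tau$ as in Theorem~$\ref{thm values}\,(4)$.
\end{Lem}

\begin{proof}
For $p=3$ or $7$, we identify $\R^{p+1}$ with the quaternions or the octonions. Left multiplication by $u$ is admissible with $s=|u|^2$. The map $x\mapsto ux\bar u$ on the imaginary part is admissible with $s=|u|^4$, and it remains so after adding a block $|u|^2\Id$ of any size. The second map generates $\pi_p\SO(p)$, the two together generate $\pi_p\SO(p+1)$, and $\pi_3\SO(3)$ has index $2$ in $\pi_3\SO(6)$ \cite{Ste51,TSY57}.

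For $p=q=2k$, we write $u=(t,z)\in\R\times\C^k$ and put
\[P(u)=(t^2+|z|^4)\Id+2i\,(t+i|z|^2)\,zz^*,\]
seen as a real matrix of size $2k$. Then $\beta=P/(t^2+|z|^4)$ is the identity on $z^\perp$ and multiplies $z$ by
\[\frac{t+i|z|^2}{t-i|z|^2}.\]
So $\beta$ is unitary, and $P$ is admissible with $s=(t^2+|z|^4)^2$. On the unit sphere, the displayed eigenvalue goes once around the circle, from $1$ to $1$, as $t$ runs through $[-1,1]$. The characteristic map of the bundle $\mathrm{U}(k+1)\to\Sp^{2k+1}$ has the same description \cite[\S24]{Ste51}, so the two classes agree up to sign. The tangent bundle of $\Sp^{2k+1}$ is the sum of a trivial line bundle and the vector bundle associated with this principal $\mathrm{U}(k)$-bundle, which proves the claim.
\end{proof}

\section{Density and quotients}\label{section proof}

\begin{proof}[Proof of Theorem~$\ref{main}$]
(\ref{main:2}) By Proposition~\ref{prop plumbing}, Lemma~\ref{lem admissible} and bilinearity, the group $\Sigma(\Aut^+(\Sp^n))$ contains the following classes, each for the corresponding $n$:
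\begin{itemize}
\item all values of $\sigma_{3,3}$, $\sigma_{3,4}$, $\sigma_{7,7}$ and $\sigma_{7,8}$;
\item twice every value of $\sigma_{3,6}$;
\item the classes $\sigma_{2k,2k}(\tau,\tau)$.
\end{itemize}
By Theorem~\ref{thm values}, in each of the listed cases there is $F\in\Aut^+(\Sp^n)$ with $\Sigma(F)=\Sigma(f)$. We apply Corollary~\ref{cor identity} to $fF^{-1}$.

(\ref{main:1}) Suppose that $n$ is even, or that $n\geq13$ is odd. By Lemma~\ref{lem gromoll}, we have $\Sigma(f)=2\sigma$ with $\sigma$ fibred over $\R$, respectively over $\R^2$, and Proposition~\ref{prop double} applies. For $n=5,7,9,11$, the group $\Theta_{n+1}$ has order $1,2,6,1$ \cite{KerM63}. Then $\Sigma(f)=0$, or $n=9$ and $\Sigma(f)$ has order $3$. These cases follow from Corollary~\ref{cor identity} and from (\ref{main:2}).
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor dense}$]
Composing on the left with a reflection, we reduce to orientation preserving diffeomorphisms. The first claim is then Theorem~\ref{main}\,(\ref{main:2}). If $\Theta_{n+1}$ has odd order, then $d\,\Theta_{n+1}=\Theta_{n+1}$ and Theorem~\ref{main}\,(\ref{main:1}) applies. The group $\Theta_{13}$ has order $3$ \cite{KerM63}.
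\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor quotient}$]
For $n=6,9,14$, the finite abelian group $\Sigma(\Aut^+(\Sp^n))$ contains a cyclic subgroup of order $28$, $3$, $8128$ respectively. Every subgroup of a finite abelian group is isomorphic to one of its quotients. None of these three cyclic groups is generated by involutions.
\end{proof}

\begin{Rmk}\label{rmk open}
(1) We do not know whether the base-point in Theorem~\ref{main}\,(\ref{main:1}) can be removed. The regular families of Proposition~\ref{prop families} are only close to the identity over the equator of $\Sp^j$, so the differentials of our approximations need not extend continuously to $\infty$.

(2) We do not know whether the factor $d$ can be removed. For $n\geq5$, the first classes that Theorem~\ref{main} does not reach lie in $\Theta_9$. The theorem says nothing about $\Sp^4$.
\end{Rmk}

\end{document}
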